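\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\pr}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\np}{\nabla^{\perp}}
\newcommand{\lsm}{\lesssim}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\tv}{\tilde{v}}
\newcommand{\txi}{\tilde{\xi}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tD}{\widetilde{D}_t}
\newcommand{\VR}{\mathring{V}}
\newcommand{\co}[1]{\|#1\|_{C^0}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
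\newtheorem{defn}{Definition}[section]

\title{A Short Proof of Onsager's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Isett's theorem: for every $\alpha<1/3$, the incompressible Euler equations on $\R\times\T^3$ have a nonzero weak solution with compact support in time, velocity in $C^\alpha_{t,x}$ and pressure in $C^{2\alpha}_{t,x}$. The construction takes place on $\T^2$, so it also recovers the two-dimensional theorem of Giri and Radu. The new idea is to choose the amplitudes of the waves by feedback from a low frequency corrector. The corrector then solves one damped linear equation, globally in time, and this equation replaces both the gluing of Euler flows and the Newton iteration. The rest of each stage consists of adding one sine wave at a time, and every error it produces is an explicit divergence.
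\end{abstract}

\tableofcontents

\part{Introduction}

This paper concerns the incompressible Euler equations
\begin{equation}\label{eq:euler}
\pr_t v+\dv(v\otimes v)+\nb p=0,\qquad \dv v=0
\end{equation}
on $\R\times\T^d$, where $\T=\R/\Z$. A weak solution is a solution in the sense of distributions. The kinetic energy $\frac12\int|v|^2\,dx$ of a $C^1$ solution is constant, whereas Scheffer \cite{Sch} and Shnirelman \cite{Shn} found nonzero square integrable solutions with compact support in time. Motivated by turbulence, Onsager \cite{On} had predicted in 1949 where the transition takes place.

\begin{conj}[Positive Direction]\label{conj:pos}
Weak solutions of class $L^\infty_tC^\alpha_x$ with $\alpha>1/3$ conserve energy.
\end{conj}

\begin{conj}[Negative Direction]\label{conj:neg}
For each $\alpha<1/3$, some weak solution of class $L^\infty_tC^\alpha_x$ does not conserve energy.
\end{conj}

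Both statements are now theorems. The first is due to Constantin, E and Titi \cite{CET}, after work of Eyink \cite{Ey}. De Lellis and Sz\'ekelyhidi \cite{DLS1,DLS2} approached the second by convex integration and proved it for $\alpha<1/10$. The range was extended to $\alpha<1/5$ in \cite{I17,BDIS}. Isett \cite{I18} reached $1/3$ in three dimensions. He glued exact Euler flows together to confine the error to separated time intervals, and then removed it with the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} shortened this argument considerably and also prescribed the energy profile. Theirs is the simplest earlier proof known to us.

Other routes have been found since. Novack and Vicol \cite{NV} reach $1/3$ in $L^3$-based spaces with intermittent pipe flows. Giri and Radu \cite{GR} proved Conjecture~\ref{conj:neg} for $d=2$, and hence for all $d\geq2$, by running a Newton iteration inside each stage of the convex integration. Giardi and Sz\'ekelyhidi \cite{GS} recently treated ideal magnetohydrodynamics, and they point out that their method reproves the result of \cite{GR} without a Newton iteration. It uses Lagrangian displacements, the Galbrun equation and estimates for advective derivatives of high order.

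Our aim is a simpler proof of the following statement, whose case $d=3$ is the main theorem of \cite{I18}.

\begin{thm}\label{thm:main}
Let $d\geq2$ and $0<\alpha<1/3$. Then \eqref{eq:euler} has a weak solution with
\[
v\in C^\alpha_{t,x}(\R\times\T^d),\qquad p\in C^{2\alpha}_{t,x}(\R\times\T^d),
\]
such that $v$ is not identically zero and vanishes outside a bounded time interval. In particular, $v$ does not conserve energy.
\end{thm}

As usual, we improve a solution of \eqref{eq:euler} with an error $\dv R$ by adding waves of high frequency. The obstacle to reaching $1/3$ is the interaction between different waves. Following Cheskidov and Luo \cite{CL1,CL2} and Giri and Radu \cite{GR}, we let only one wave be present at each time. One wave can cancel only a rank one stress, so a low frequency corrector must account for the difference between $R$ and that stress. In \cite{GR} the amplitudes are computed from $R$ beforehand, and the corrector solves the linearized Euler equations. It is controlled only for a short time and must be cut off. The cutoff error is too large to be accepted, so the procedure is repeated, and the number of repetitions tends to infinity as $\alpha\to1/3$.

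We compute the amplitudes from the corrector instead. To see the effect, suppose that the background velocity is zero and that $R=\sum_{i=1}^3R_i\,f_i\otimes f_i$ for three fixed vectors $f_i\in\R^2$. Take the corrector to be the divergence free part of $\dv r$, where $r=\sum_i r_i\,f_i\otimes f_i$. Let the three directions take turns on time intervals of length $\tau$, and give the wave in direction $f_i$ the squared amplitude $\rho+r_i/\tau$, up to a time cutoff. Here $\rho$ is a constant, which the divergence does not see. The balance of momentum becomes
\[
\pr_tr_i+\mu_i(t)\,r_i=-R_i,
\]
where $\mu_i\geq0$ is periodic with mean $1/(3\tau)$. Thus $r_i$ stores the error while its wave is off, and is drained while its wave is on. It remains of size $\tau\co{R}$ for all time. A background velocity $v$ adds a transport term and terms of size $\co{\nb v}(|r|+\tau\rho)$, and the damping controls these when $\tau\co{\nb v}$ is small. So there is nothing to glue and nothing to repeat.

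Two further choices keep the proof short. We allow $R$ to be nonsymmetric, and then the stream function of the wave displays each of its errors as a divergence. We also truncate in frequency at the end of each stage, so that only two sup norm bounds have to be propagated. In comparison with \cite{I18,BDSV}, the proof needs no existence or stability theory for the Euler equations, no Mikado flows, no stationary phase lemma, and no commutator estimate other than the Leibniz rule. In comparison with \cite{GR}, it needs no inner iteration, no mollification along the flow, and no inductive bounds on the pressure or on advective derivatives. The only result quoted beyond elementary analysis is the $L^q$ boundedness of Fourier multipliers of order zero. We do not prescribe the energy profile as \cite{BDSV} does, and our solutions depend on two space variables, like those of \cite{GR}.

To our knowledge the damped equation \eqref{eq:damped} is new in this subject, although it resembles the nudging used in data assimilation \cite{AOT}. Much of what surrounds it is borrowed. The Euler--Reynolds iteration is from \cite{DLS1}, and transported phase functions are from \cite{I17}. Evolving an anti-divergence by a nonlocal transport equation is an idea of \cite{I17,I18}. Identity \eqref{eq:bracket} is the planar form of the vector potential identity used in \cite{BDSV}. From \cite{GR} we take the shear waves with disjoint time supports, the use of the linearized Euler operator, the transport of the phases by the corrected velocity, and the balance of errors that fixes $\tau$. Frequency localized iterates appear in \cite{BSV}, and nonsymmetric stresses appear, for instance, in \cite{MQ}.

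\numberwithin{equation}{section}

\section{Organization of Paper}

Section~\ref{sec:notation} fixes notation and proves the identities on which the construction rests. Part~\ref{part:main} states the Main Lemma and reduces it to three sublemmas. The Damping Lemma, which contains the new idea, is proved in Sections~\ref{sec:construction}--\ref{sec:proofDamping}. The Convex Integration Lemma is proved in Sections~\ref{sec:ansatz}--\ref{sec:errors}, and the Regularization Lemma in Section~\ref{sec:reg}. Section~\ref{sec:proofMain} deduces Theorem~\ref{thm:main}. The Appendix proves two known facts, on transport equations and on regularity in time.

\section{Notation and Preliminaries}\label{sec:notation}

We work on $\T^2$. The symbol $\nb$ and the multi-indices $\nu$ refer to the space variables. The norm $\co{g}$ is a supremum over space and time, and $\|g\|_{C^1}=\co{g}+\co{\nb g}$. Summing over repeated indices, we set
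\[
(Du)^{ij}=\pr_ju^i,\quad (u\otimes w)^{ij}=u^iw^j,\quad (\dv A)^i=\pr_jA^{ij},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad \np=J\nb .
\]

\paragraph{Fourier multipliers.}
The operator $\Delta^{-1}$ is taken to annihilate constants. A \emph{multiplier of order $s$} is a Fourier multiplier whose symbol is smooth and homogeneous of degree $s$ on $\R^2\setminus\{0\}$. We use the theorem of Calder\'on and Zygmund \cite{CZ} that multipliers of order $0$ are bounded on $L^q(\T^2)$ for $1<q<\infty$. An example, acting on matrix fields, is
\[
\Sym A=Dz+(Dz)^T-(\dv z)\Id,\qquad z=\Delta^{-1}\dv A .
\]
The matrix $\Sym A$ is symmetric, and $\dv\Sym A=\Delta z=\dv A$.

A function has \emph{degree at most $\Lambda$} if its spatial Fourier coefficients vanish at all frequencies $m\in\Z^2$ with $|m|>\Lambda$. Fix a smooth even function $\omega$ on $\R^2$ that equals $1$ for $|m|\leq1/4$ and $0$ for $|m|\geq1/2$, and let $P_\Lambda$ be the operator with symbol $\omega(m/\Lambda)$. It is convolution with a rescaled Schwartz function that has integral $1$ and vanishing higher moments. By Taylor's formula,
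\begin{equation}\label{eq:P}
\co{P_\Lambda g}\leq C\co{g},\qquad \co{g-P_\Lambda g}\leq C_k\Lambda^{-k}\co{\nb^kg}.
\end{equation}
If $g$ has degree at most $\Lambda$, then $g=P_{4\Lambda}g$, which gives Bernstein's inequality $\co{\nb^kg}\leq C_k\Lambda^k\co{g}$.

\paragraph{Orders of magnitude.}
Each stage of the construction has one large parameter $\Xi$. We write $X\lsm Y$ if $X\leq CY$ for all sufficiently large $\Xi$. The constant and the threshold for $\Xi$ may depend only on the fixed exponents $\beta,\kappa,\ep$ chosen below and on the number of derivatives being estimated. We write
\[
g=O_\Lambda(A)\quad\text{if}\quad\co{\nb^kg}\lsm\Lambda^kA\ \text{ for each }k\geq0,\qquad\text{and}\qquad O(A)=O_\Xi(A).
\]
Thus $O_\Lambda(A)\,O_\Lambda(B)=O_\Lambda(AB)$ and $\nb O(A)=O(\Xi A)$. A function that is $O(A)$ is also $O_\Lambda(A)$ for $\Lambda\geq\Xi$. The Main Lemma will use only finitely many values of $k$, so one threshold serves for the whole iteration.

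\paragraph{Identities.}
For a scalar $h$ and a vector field $Z$,
\begin{equation}\label{eq:bracket}
\np h=\dv(hJ),\qquad \dv(Z\otimes\np h)=\np h\cdot\nb Z=\dv(h\,DZ\,J).
\end{equation}
The last equality holds because $J^{kj}\pr_j\pr_kZ^i=0$. For a divergence free field $u$, let
\[
L_uw=\pr_tw+u\cdot\nb w+w\cdot\nb u
\]
be the linearized Euler operator. Since $Du$ is trace free, $-J(Du)^T=Du\,J$.

\begin{prop}\label{prop:L}
If $\dv u=0$ and $w=\np h=\dv A$, then
\begin{equation}\label{eq:L}
L_uw=\dv\big[(\pr_t+u\cdot\nb)A-A(Du)^T+h\,Du\,J\big].
\end{equation}
\end{prop}

\begin{proof}
We have $u^k\pr_k\pr_jA^{ij}=\pr_j(u^k\pr_kA^{ij})-\pr_k(A^{ij}\pr_ju^k)$, because $\pr_ku^k=0$. This accounts for the first two terms. The third is \eqref{eq:bracket} with $Z=u$.
\end{proof}

We will differentiate transport equations with the Leibniz rule in the form
\begin{equation}\label{eq:leibniz}
\pr^\nu(u\cdot\nb g)-u\cdot\nb\pr^\nu g=\sum_{0\neq\nu'\leq\nu}\binom{\nu}{\nu'}\,\pr^{\nu'}u\cdot\nb\pr^{\nu-\nu'}g .
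\end{equation}
Each term on the right has at least one derivative on $u$ and at most $|\nu|$ derivatives on $g$.

\part{The Main Lemma and Sublemmas}\label{part:main}

Fix $0<\beta<1/3$, and choose $\kappa>0$ with $\beta+\kappa<1/3$. Then choose $\ep>0$ so small that
\begin{equation}\label{eq:exponents}
b:=1+3\kappa+4\ep\qquad\text{satisfies}\qquad(\beta+\kappa)(b-1)<\kappa-\ep .
\end{equation}
This is possible because at $\ep=0$ the inequality reads $3(\beta+\kappa)<1$. Note that $\ep<\kappa<1/3$.

\begin{defn}
An \textbf{Euler--Reynolds flow} is a pair $(v,R)$, consisting of a smooth vector field and a smooth matrix field on $\R\times\T^2$, such that for some smooth $p$
\[
\pr_tv+\dv(v\otimes v)+\nb p=\dv R,\qquad\dv v=0 .
\]
The \textbf{stress} $R$ need not be symmetric.
\end{defn}

Let $(v,R)$ be such a flow and let $\dv w=0$. Expanding the quadratic term shows that
\begin{equation}\label{eq:perturb}
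L_vw=\dv Q+\text{a gradient}\quad\Longrightarrow\quad(v+w,\ R+Q+w\otimes w)\text{ is an Euler--Reynolds flow.}
\end{equation}

\begin{defn}
An Euler--Reynolds flow has \textbf{level $\Xi$} if $v$ and $R$ have degree at most $\Xi$ and
\[
\|v\|_{C^1}\leq\Xi^{1-\beta},\qquad\co{R}\leq\Xi^{-2(\beta+\kappa)} .
\]
\end{defn}

\begin{lem}[The Main Lemma]\label{lem:main}
There is $\Xi_*=\Xi_*(\beta,\kappa,\ep)$ with the following property. Let $(v,R)$ be an Euler--Reynolds flow of level $\Xi\geq\Xi_*$ that vanishes for $|t|\geq T$, where $T>0$. Then there is an Euler--Reynolds flow $(v_1,R_1)$ of level $\Xi^b$ that vanishes for $|t|\geq T_1:=T+\Xi^{-1/3}$ and satisfies
\[
\co{v_1-v}\leq\Xi^{-b\beta}.
\]
\end{lem}

\section{The Main Sublemmas}

From here through Section~\ref{sec:reg}, $(v,R)$ is as in the Main Lemma. Define
\begin{equation}\label{eq:params}
\rho=\Xi^{-2(\beta+\kappa)+2\ep},\qquad\tau=\Xi^{\beta-1-2\ep},\qquad
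\si=\Xi\tau\rho^{1/2}=\Xi^{-\kappa-\ep},\qquad\la=2\pi\lceil\Xi\si^{-3}\rceil .
\end{equation}
The waves will have amplitude $\rho^{1/2}$, lifetime $\tau$ and frequency $\la$. Note that $\Xi/\la\leq\si^3$ and $\la\lsm\Xi^{b-\ep}$. By Bernstein's inequality,
\begin{equation}\label{eq:input}
Dv=O(\delta/\tau),\qquad R=O(\delta\rho),\qquad\text{where }\delta:=\Xi^{-2\ep}.
\end{equation}
For $I\in\Z$ put $\TT_I=[I\tau,(I+1)\tau]$. A \emph{phase} on $\TT_I$ is a function $m\cdot x+g(t,x)$, where $m\in\Z^2$ and $g$ is smooth on $\TT_I\times\T^2$. If $\xi$ is a phase, then $\nb\xi$ and $e^{i\la\xi}$ are periodic in $x$.

The first sublemma changes the stress into one that has rank at most one at each time, apart from a small remainder.

\begin{lem}[The Damping Lemma]\label{lem:damping}
There is an Euler--Reynolds flow $(\tv,\tR)$ of the form
\[
\tv=v+y,\qquad\tR=E-\sum_Ia_I^2\,\tF_I\otimes\tF_I,\qquad\tF_I=\np\txi_I .
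\]
Here $\txi_I$ is a phase on $\TT_I$, the function $a_I$ is smooth with time support in the interior of $\TT_I$, and $y$, $E$, $a_I$ vanish for $|t|\geq T_1$. With $\tD=\pr_t+\tv\cdot\nb$, we have, uniformly in $I$,
\begin{gather}
y=O(\si\rho^{1/2}),\qquad D\tv=O(1/\tau),\qquad E=O(\si^2\rho),\label{eq:yE}\\
a_I=O(\rho^{1/2}),\qquad\tD a_I=O(\rho^{1/2}/\tau),\qquad\nb\txi_I=O(1),\qquad\tD\txi_I=0 .\label{eq:axi}
\end{gather}
\end{lem}

\begin{lem}[The Convex Integration Lemma]\label{lem:convex}
Given $(\tv,\tR)$ as in Lemma~\ref{lem:damping}, there is an Euler--Reynolds flow $(v_*,R_*)$ that vanishes for $|t|\geq T_1$ and satisfies
\[
v_*-v=O_\la(\rho^{1/2}),\qquad R_*=O_\la(\si^2\rho).
\]
\end{lem}

\begin{lem}[The Regularization Lemma]\label{lem:reg}
Given $(v_*,R_*)$ as in Lemma~\ref{lem:convex}, there is an Euler--Reynolds flow $(v_1,R_1)$ of degree at most $\Xi^b$ that vanishes for $|t|\geq T_1$ and satisfies
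\[
\co{v_1-v}\lsm\rho^{1/2},\qquad\co{R_1}\lsm\si^2\rho .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Apply the three sublemmas in turn. By \eqref{eq:exponents}, as $\Xi\to\infty$,
\[
\rho^{1/2}=\Xi^{-\beta-(\kappa-\ep)}=o(\Xi^{-b\beta}),\qquad
\si^2\rho=\Xi^{-2(\beta+\kappa)-2\kappa}=o(\Xi^{-2b(\beta+\kappa)}).
\]
This gives the required bounds on $v_1-v$ and $R_1$ for large $\Xi$. The remaining bound follows from Bernstein's inequality:
\[
\|v_1\|_{C^1}\leq\Xi^{1-\beta}+C\,\Xi^b\co{v_1-v}=o(\Xi^{b(1-\beta)}).\qedhere
\]
\end{proof}

\part{The Damping Sublemma}

\section{The Damping Construction}\label{sec:construction}

Write $D_t=\pr_t+v\cdot\nb$, and let
\[
f_1=(1,0),\qquad f_2=(0,1),\qquad f_3=(1,1).
\]
Every symmetric matrix $A$ has a unique expansion $A=\sum_{i=1}^3A_i\,f_i\otimes f_i$. For $I\in\Z$, the subscripts of the vector $f_I$ and of the coefficient $A_I$ are read modulo $3$. Fix $\chi\in C_c^\infty((0,1))$ with $\int\chi^2=1$, and set $\chi_I(t)=\chi(t/\tau-I)$. At each time at most one $\chi_I$ is nonzero.

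Let $\xi_I$ be the phase on $\TT_I$ determined by
\[
D_t\xi_I=0,\qquad\xi_I(I\tau,x)=-(Jf_I)\cdot x,
\]
and let $F_I=\np\xi_I$. Then $F_I=f_I$ at time $I\tau$, and $D_tF_I=-J(Dv)^T\nb\xi_I=Dv\,F_I$. Hence $D_t(F_I-f_I)=Dv\,(F_I-f_I)+Dv\,f_I$. By \eqref{eq:input} and the basic transport estimate, Proposition~\ref{prop:transport},
\begin{equation}\label{eq:F}
F_I-f_I=O(\delta)\qquad\text{on }\TT_I .
\end{equation}

Our unknown is a symmetric matrix field $r$. Its divergence has the Helmholtz decomposition
\[
\dv r=\np\psi+\nb\phi,\qquad\psi=\Delta^{-1}\np\cdot\dv r,\qquad\phi=\Delta^{-1}\dv\dv r .
\]
Both $\psi$ and $\phi$ are obtained from $r$ by multipliers of order $0$. Up to a cutoff in time, the corrector will be $\np\psi$. Proposition~\ref{prop:L} with $A=r-\phi\Id$ gives
\begin{equation}\label{eq:Lpsi}
L_v\np\psi=\dv\big(D_tr+B[r]\big)-\nb D_t\phi,\qquad B[r]:=\psi\,Dv\,J-(r-\phi\Id)(Dv)^T .
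\end{equation}
The term $\nb D_t\phi$ goes into the pressure and never has to be estimated.

We define $r$ on $[-T-1,T+1]\times\T^2$ as the solution of the linear problem
\begin{equation}\label{eq:damped}
\begin{gathered}
D_tr+\Sym\big(R+B[r]\big)+\sum_I\chi_I^2\Big[\Big(\rho+\frac{r_I}{\tau}\Big)F_I\otimes F_I-\rho\,f_I\otimes f_I\Big]=0,\\
r(-T-1,\cdot)=0 .
\end{gathered}
\end{equation}
The matrices $\chi_I^2\rho\,f_I\otimes f_I$ do not depend on $x$. So taking the divergence of \eqref{eq:damped} and using \eqref{eq:Lpsi}, we obtain
\begin{equation}\label{eq:balance}
L_v\np\psi=-\dv\Big[R+\sum_I\chi_I^2\Big(\rho+\frac{r_I}{\tau}\Big)F_I\otimes F_I\Big]-\nb D_t\phi .
\end{equation}

\section{Existence and Estimates for the Anti-Divergence}

\begin{prop}[The Damping Proposition]\label{prop:damping}
Problem \eqref{eq:damped} has a smooth symmetric solution, and
\[
r=O(\Xi^{-\ep}\tau\rho),\qquad\psi=O(\Xi^{-\ep}\tau\rho),\qquad D_tr=O(\Xi^{-\ep}\rho).
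\]
\end{prop}

\begin{proof}
\emph{Existence.} The equation has the form $D_tr=K(t)r+g$ in the space of symmetric matrix fields. Here $g$ is smooth, and $K(t)$ is built from multipliers of order $0$ and multiplications by smooth functions of $(t,x)$. Both $K(t)$ and composition with the flow of $v$ are bounded on each $H^k(\T^2)$, uniformly on our compact time interval. Set $r^{(0)}=0$ and solve $D_tr^{(n+1)}=Kr^{(n)}+g$ with zero initial data. Integrating along the flow gives
\[
\|(r^{(n+1)}-r^{(n)})(t)\|_{H^k}\leq C\int_{-T-1}^t\|(r^{(n)}-r^{(n-1)})(s)\|_{H^k}\,ds
\]
with $C$ independent of $n$. The differences therefore decay factorially, and $r^{(n)}$ converges in $C_tH^k$ for every $k$. The limit solves \eqref{eq:damped}, and the equation then shows that it is smooth in time as well.

\emph{Norms.} Let $q=2/\ep>2$, and set
\[
\|g\|_k=\sup_{|t|\leq T+1}\ \sum_{|\nu|\leq k}\Xi^{-|\nu|}\|\pr^\nu g(t)\|_{L^q(\T^2)} .
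\]
Multipliers of order $0$ are bounded in this norm. If $h=O(A)$, then $\|h\|_k\lsm A$ and $\|hg\|_k\lsm A\|g\|_k$. Sobolev's inequality on squares of side $1/\Xi$ gives $\co{g}\lsm\Xi^{2/q}\|g\|_1$. Applying it to the derivatives of $g$, we see that
\begin{equation}\label{eq:sobolev}
\|g\|_k\lsm A\ \text{ for each }k\qquad\Longrightarrow\qquad g=O(\Xi^\ep A).
\end{equation}

\emph{Damping.} In the basis $f_i\otimes f_i$, equation \eqref{eq:damped} reads
\begin{equation}\label{eq:components}
(D_t+\mu_i)\,r_i=G_i,\qquad\mu_i(t)=\frac1\tau\sum_{I\equiv i\ (\mathrm{mod}\ 3)}\chi_I^2(t),\qquad i=1,2,3,
\end{equation}
where
\[
G=-\Sym\big(R+B[r]\big)-\sum_I\chi_I^2\Big(\rho+\frac{r_I}{\tau}\Big)\big(F_I\otimes F_I-f_I\otimes f_I\big).
\]
By \eqref{eq:input} and \eqref{eq:F}, every term of $G$ carries a factor $\delta$:
\begin{equation}\label{eq:G}
\|G\|_k\lsm\delta\rho+\delta\tau^{-1}\|r\|_k .
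\end{equation}
The function $\mu_i$ is nonnegative and $3\tau$-periodic, with integral $1$ over a period. Hence $\int_s^t\mu_i\geq\frac{t-s}{3\tau}-1$ for $s\leq t$. Let $g$ be any smooth function that vanishes at time $-T-1$. Duhamel's formula along the flow of $v$, which preserves area, gives
\begin{equation}\label{eq:duhamel}
\|g(t)\|_{L^q}\leq\int_{-T-1}^te^{1-\frac{t-s}{3\tau}}\,\|(D_t+\mu_i)g(s)\|_{L^q}\,ds\leq9\tau\,\|(D_t+\mu_i)g\|_0 .
\end{equation}
Take $g=\pr^\nu r_i$ with $|\nu|\leq k$. From \eqref{eq:components}, \eqref{eq:leibniz} and $Dv=O(\delta/\tau)$ we get
\[
\Xi^{-|\nu|}\|(D_t+\mu_i)\pr^\nu r_i\|_0\lsm\|G\|_k+\delta\tau^{-1}\|r\|_k .
\]
Together with \eqref{eq:G} and \eqref{eq:duhamel}, this yields
\[
\|r\|_k\lsm\delta\tau\rho+\delta\|r\|_k .
\]
The norm $\|r\|_k$ is finite and $\delta=\Xi^{-2\ep}$, so the last term can be absorbed when $\Xi$ is large. Thus $\|r\|_k\lsm\delta\tau\rho$, and consequently $\|\psi\|_k\lsm\delta\tau\rho$. Now \eqref{eq:components} and \eqref{eq:G} give $\|D_tr\|_k\lsm\delta\rho$. The Proposition follows from \eqref{eq:sobolev}.
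\end{proof}

\section{Proof of the Damping Lemma}\label{sec:proofDamping}

Choose a smooth function $\zeta(t)\in[0,1]$ that equals $1$ for $|t|\leq T$ and $0$ for $|t|\geq T_1$, with $|\zeta'|\lsm\Xi^{1/3}$. Since $\si^2/\tau=\Xi^{1-\beta-2\kappa}\geq\Xi^{1/3}$, we have $|\zeta'|\lsm\si^2/\tau$. Define
\[
y=\zeta^2\,\np\psi,\qquad\tv=v+y,\qquad a_I=\zeta\chi_I\,\rho^{1/2}\Big(1+\frac{r_I}{\tau\rho}\Big)^{1/2},
\]
where $y$ and $a_I$ are extended by zero to all times. By Proposition~\ref{prop:damping}, $r_I/(\tau\rho)=O(\Xi^{-\ep})$. So for large $\Xi$ the square root is smooth, and the chain rule gives $(1+r_I/(\tau\rho))^{\pm1/2}=O(1)$. Recalling that $\Xi\tau\rho=\si\rho^{1/2}$, we also obtain
\[
y=O(\Xi\tau\rho)=O(\si\rho^{1/2}),\qquad Dy=O(\si^2/\tau),\qquad\tD r=D_tr+y\cdot\nb r=O(\rho).
\]
Together with $|(\zeta\chi_I)'|\lsm1/\tau$, these prove the bounds on $y$, $D\tv$, $a_I$ and $\tD a_I$ in \eqref{eq:yE}--\eqref{eq:axi}.

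Let $\txi_I$ be the phase on $\TT_I$ that solves $\tD\txi_I=0$ and agrees with $\xi_I$ at time $I\tau$. Then
\[
\tD(\txi_I-\xi_I)=-y\cdot\nb\xi_I=O(\Xi\tau\rho).
\]
Proposition~\ref{prop:transport} gives $\txi_I-\xi_I=O(\Xi\tau^2\rho)$. Hence $\tF_I=\np\txi_I$ satisfies
\begin{equation}\label{eq:flowError}
\tF_I-F_I=O(\Xi^2\tau^2\rho)=O(\si^2),
\end{equation}
and in particular $\nb\txi_I=O(1)$.

It remains to identify the stress. We have $L_vy=\zeta^2L_v\np\psi+\dv(2\zeta\zeta'\psi J)$ and $\zeta^2R=R$. By \eqref{eq:balance} and \eqref{eq:perturb}, $(\tv,\tR)$ is an Euler--Reynolds flow with
\[
\tR=y\otimes y+2\zeta\zeta'\psi J-\sum_Ia_I^2\,F_I\otimes F_I .
\]
This has the form stated in the Lemma, with
\[
E=y\otimes y+2\zeta\zeta'\psi J+\sum_Ia_I^2\big(\tF_I\otimes\tF_I-F_I\otimes F_I\big).
\]
All three terms vanish for $|t|\geq T_1$. They are $O(\si^2\rho)$ by the bound on $y$, the bounds on $\zeta'$ and $\psi$, and \eqref{eq:flowError}, respectively. This proves Lemma~\ref{lem:damping}.\qed

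\part{The Convex Integration and Regularization Sublemmas}

\section{Ansatz for the Correction}\label{sec:ansatz}

To prove Lemma~\ref{lem:convex}, we set
\[
v_*=\tv+V,\qquad V=\np h,\qquad h=\frac{\sqrt2}{\la}\sum_Ia_I\sin(\la\txi_I).
\]
The summands have disjoint time supports. We therefore work on one interval $\TT_I$ and drop the index. Each new stress term below vanishes outside the time support of $a$, so the pieces fit together smoothly and vanish for $|t|\geq T_1$. We have
\[
V=\VR+\frac{\sqrt2}{\la}\sin(\la\txi)\,\np a,\qquad\VR:=\sqrt2\,a\cos(\la\txi)\,\tF .
\]
Since $\nb\txi=O(1)$ and $\la\geq\Xi$, the chain rule gives $e^{i\la\txi}=O_\la(1)$. Thus \eqref{eq:axi} implies
\begin{equation}\label{eq:V}
\VR=O_\la(\rho^{1/2}),\qquad V-\VR=O_\la\Big(\frac{\Xi\rho^{1/2}}{\la}\Big),\qquad
h=O_\la\Big(\frac{\rho^{1/2}}{\la}\Big),\qquad\tD h=O_\la\Big(\frac{\rho^{1/2}}{\la\tau}\Big).
\end{equation}
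The last bound uses $\tD\txi=0$. In particular, $v_*-v=y+V=O_\la(\rho^{1/2})$.

\section{The Error Terms}\label{sec:errors}

For the terms linear in $V$, Proposition~\ref{prop:L} with $A=hJ$ gives
\[
L_{\tv}V=\dv R_T,\qquad R_T:=(\tD h)J+2h\,D\tv\,J .
\]
For the quadratic term, the identity $2\cos^2s=1+\cos2s$ gives
\[
\VR\otimes\VR=a^2\,\tF\otimes\tF+(a^2\tF)\otimes\np\Big(\frac{\sin(2\la\txi)}{2\la}\Big).
\]
The first term cancels the rank one part of $\tR$. By \eqref{eq:bracket}, the second has the same divergence as
\[
R_H:=\frac{\sin(2\la\txi)}{2\la}\,D(a^2\tF)\,J .
\]
It follows from \eqref{eq:perturb} that $(v_*,R_*)$ is an Euler--Reynolds flow with
\[
R_*=E+R_T+R_H+R_S,\qquad R_S:=V\otimes V-\VR\otimes\VR .
\]
From \eqref{eq:yE}, \eqref{eq:axi} and \eqref{eq:V} we read off
\[
E=O(\si^2\rho),\qquad R_T=O_\la\Big(\frac{\rho^{1/2}}{\la\tau}\Big)=O_\la\Big(\frac{\Xi}{\la}\cdot\frac{\rho}{\si}\Big),\qquad R_H,\ R_S=O_\la\Big(\frac{\Xi}{\la}\,\rho\Big).
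\]
Since $\Xi/\la\leq\si^3$, all four terms are $O_\la(\si^2\rho)$. This proves Lemma~\ref{lem:convex}.\qed

\section{The Regularization Step}\label{sec:reg}

We now prove Lemma~\ref{lem:reg}. Let $P=P_{\Xi^b}$. Applying $P$ to the equations for $(v_*,R_*)$ shows that
\[
v_1=Pv_*,\qquad R_1=PR_*+v_1\otimes v_1-P(v_*\otimes v_*)
\]
is an Euler--Reynolds flow. It has degree at most $\Xi^b$ and vanishes for $|t|\geq T_1$. For large $\Xi$ we have $Pv=v$, so $\co{v_1-v}=\co{P(v_*-v)}\lsm\rho^{1/2}$.

For the stress, the crude bounds $v_*=O_\la(\Xi)$ and $v_*\otimes v_*=O_\la(\Xi^2)$ suffice. Since $\la/\Xi^b\lsm\Xi^{-\ep}$, inequality \eqref{eq:P} with $k=\lceil4/\ep\rceil$ gives
\[
\co{v_*-v_1}\lsm\Xi^{-3},\qquad\co{v_*\otimes v_*-P(v_*\otimes v_*)}\lsm\Xi^{-2}.
\]
The first of these implies $\co{v_1\otimes v_1-v_*\otimes v_*}\lsm\Xi^{-2}$. Therefore $\co{R_1}\lsm\si^2\rho+\Xi^{-2}$. As $\si^2\rho=\Xi^{-2\beta-4\kappa}\geq\Xi^{-2}$, Lemma~\ref{lem:reg} follows.\qed

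\section{Proof of the Main Theorem}\label{sec:proofMain}

It is enough to treat $d=2$. Indeed, a planar solution $(v,p)$ gives the solution with velocity $(v^1,v^2,0,\dots,0)$ and pressure $p$ on $\T^d$, independent of $x_3,\dots,x_d$. Given $\alpha$, choose $\alpha<\gamma<\beta<1/3$, and let $\kappa,\ep,b$ be as in \eqref{eq:exponents}.

\subsection{The Base Case}

Let $N\geq\Xi_*$ be a large integer. Fix a smooth function $\eta(t)\in[0,1]$ that vanishes for $|t|\geq1$ and has $\eta(0)=1$. Set
\[
v_{(0)}=\frac{\eta(t)}{10N^\beta}\sin(2\pi Nx_2)\,f_1,\qquad
R_{(0)}=-\frac{\eta'(t)}{20\pi N^{1+\beta}}\cos(2\pi Nx_2)\,f_1\otimes f_2 .
\]
Then $\dv v_{(0)}=0$, $\dv(v_{(0)}\otimes v_{(0)})=0$ and $\pr_tv_{(0)}=\dv R_{(0)}$. Since $2(\beta+\kappa)<1$, this Euler--Reynolds flow has level $N$ when $N$ is large.

\subsection{Iteration of the Main Lemma}

Put $\Xi_{(n)}=N^{b^n}$. Lemma~\ref{lem:main} produces flows $(v_{(n)},R_{(n)})$ of level $\Xi_{(n)}$ with
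\begin{equation}\label{eq:increments}
\co{v_{(n)}-v_{(n-1)}}\leq\Xi_{(n)}^{-\beta},\qquad n\geq1 .
\end{equation}
All of them vanish for $|t|\geq1+\sum_n\Xi_{(n)}^{-1/3}$, and this sum is finite. Thus $v_{(n)}$ converges uniformly to a continuous, divergence free field $v$ with compact support in time, while $R_{(n)}\to0$ uniformly. Let $\mathbb{P}=\Id-\nb\Delta^{-1}\dv$. We pass to the limit, in the sense of distributions, in
\[
\pr_tv_{(n)}+\mathbb{P}\dv\big(v_{(n)}\otimes v_{(n)}-R_{(n)}\big)=0 .
\]
This shows that $v$ solves \eqref{eq:euler} with $p=-\Delta^{-1}\dv\dv(v\otimes v)$.

\subsection{Nontriviality and Regularity of the Solution}

Since $b^n\geq1+n(b-1)$, for large $N$ we have
\[
\co{v-v_{(0)}}\leq N^{-\beta}\sum_{n\geq1}N^{-n\beta(b-1)}<\tfrac1{10}N^{-\beta}=\co{v_{(0)}} .
\]
Hence $v\neq0$. By Bernstein's inequality and interpolation, the increment in \eqref{eq:increments} has $L^\infty_tC^\gamma_x$ norm at most $C\,\Xi_{(n)}^{\gamma-\beta}$. These bounds are summable, so $v\in L^\infty_tC^\gamma_x$. Proposition~\ref{prop:time} now gives $v\in C^\alpha_{t,x}$ and $p\in C^{2\alpha}_{t,x}$, which completes the proof of Theorem~\ref{thm:main}.\qed

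\appendix
\section{Appendix}

We first prove the standard transport estimate used in Sections~\ref{sec:construction} and~\ref{sec:proofDamping}.

\begin{prop}\label{prop:transport}
Let $u$, $M$, $g$, $H$ be smooth on $\TT_I\times\T^2$, with $M$ matrix valued, and suppose that
\[
(\pr_t+u\cdot\nb)g=Mg+H,\qquad g(I\tau,\cdot)=0 .
\]
If $Du=O(1/\tau)$, $M=O(1/\tau)$ and $H=O(A)$, then $g=O(\tau A)$.
\end{prop}

\begin{proof}
Let $n_k(t)=\sum_{|\nu|\leq k}\Xi^{-|\nu|}\|\pr^\nu g(t)\|_{L^\infty}$. Differentiate the equation using \eqref{eq:leibniz}, and integrate along the flow of $u$. This gives $n_k(t)\lsm\int_{I\tau}^t(\tau^{-1}n_k(s)+A)\,ds$. The interval has length $\tau$, so Gronwall's inequality yields $n_k\lsm\tau A$.
\end{proof}

The next fact is due to Isett \cite{I13}; see also \cite{CDR}. We include a proof for the planar case, which uses the decomposition of the pressure into frequency increments from \cite{I13}.

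\begin{prop}\label{prop:time}
Let $0<\alpha<\gamma<1/2$. Let $v\in L^\infty_tC^\gamma_x$ be a continuous weak solution of \eqref{eq:euler} on $\R\times\T^2$, with compact support in time and with pressure $p=-\Delta^{-1}\dv\dv(v\otimes v)$. Then $v\in C^\alpha_{t,x}$ and $p\in C^{2\alpha}_{t,x}$.
\end{prop}

\begin{proof}
Say that a sequence $(g_j)_{j\geq1}$ has \emph{decay $s$} if $g_j$ has degree at most $C2^j$ and
\[
\co{g_j}+2^{-j}\co{\pr_tg_j}\leq C2^{-sj},
\]
with $C$ independent of $j$. Decay exponents add under products. If $0<s'<s<1$, then Bernstein's inequality and interpolation give $\|g_j\|_{C^{s'}_{t,x}}\leq C2^{(s'-s)j}$, so that $\sum_jg_j\in C^{s'}_{t,x}$.

Let $\Pi_j=P_{2^j}-P_{2^{j-1}}$. If $K$ is a multiplier of order $s$, then $2^{-sj}K\Pi_j$ is convolution with a fixed Schwartz function of integral zero, rescaled to length $2^{-j}$. Hence
\begin{equation}\label{eq:LP}
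\co{K\Pi_jg}\leq C2^{sj}\co{g},\qquad\co{K\Pi_jg}\leq C2^{(s-\gamma)j}\|g\|_{L^\infty_tC^\gamma_x}.
\end{equation}
The spatial mean of $v$ is constant in time, and therefore zero. So $v=\sum_{j\geq1}u_j$, where $u_j=\Pi_jv$. Write $u_j=\np\psi_j$ with $\psi_j=\Delta^{-1}\np\cdot u_j$, and let $U_j=\sum_{i<j}u_i$. We have $\pr_tu_j=-\mathbb{P}\dv\Pi_j(v\otimes v)$ and $v\otimes v\in L^\infty_tC^\gamma_x$. By \eqref{eq:LP}, $u_j$ has decay $\gamma$ and $\psi_j$ has decay $1+\gamma$. Summing a geometric series, we find that $DU_j$ has decay $\gamma-1$. The first of these facts gives $v\in C^\alpha_{t,x}$.

For the pressure, expand $v\otimes v=\sum_j(u_j\otimes u_j+u_j\otimes U_j+U_j\otimes u_j)$. A matrix field and its transpose have the same double divergence, so \eqref{eq:bracket} gives
\[
p=-\sum_j\Delta^{-1}\dv\dv Q_j,\qquad Q_j=u_j\otimes u_j+2\psi_j\,DU_j\,J .
\]
The sequence $Q_j$ has decay $2\gamma$. At most $Cj$ of the pieces $\Pi_iQ_j$ are nonzero. By the first bound in \eqref{eq:LP}, applying $\Delta^{-1}\dv\dv$ to $Q_j$ or to $\pr_tQ_j$ therefore costs at most a factor $Cj$ in $C^0$. The terms of the series for $p$ thus have decay $s$ for every $s<2\gamma$, and $p\in C^{2\alpha}_{t,x}$.
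\end{proof}

\end{document}
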